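\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,enumitem,mathptmx}
\usepackage[letterpaper,margin=1.05in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\setlist{noitemsep,topsep=1pt}

\newcommand{\A}{{\mathbb A}}
\newcommand{\aone}{{\mathbb A}^1}
\newcommand{\gm}{{\mathbb G}_m}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cplx}{{\mathbb C}}
\newcommand{\OO}{{\mathscr O}}
\newcommand{\sC}{{\mathscr C}}
\newcommand{\sF}{{\mathscr F}}
\newcommand{\sH}{{\mathscr H}}
\newcommand{\sK}{{\mathscr K}}
\newcommand{\sS}{{\mathscr S}}
\newcommand{\sX}{{\mathscr X}}
\newcommand{\sY}{{\mathscr Y}}
\newcommand{\bF}{{\mathbf F}}
\newcommand{\bW}{{\mathbf W}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator*{\colim}{colim}

\theoremstyle{plain}
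\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}[thm]{Question}
\newtheorem{thmintro}{Theorem}
\newtheorem{questionintro}[thmintro]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{construction}[thm]{Construction}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newtheorem{remintro}[thmintro]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{{\bf Smooth affine models for connected motivic homotopy types}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We characterize the compact connected motivic spaces over an infinite perfect field that are retracts of smooth schemes: they are exactly those that satisfy the cohomological vanishing imposed by Gersten resolutions. Each such space is represented by a smooth affine ind-variety, unique within a natural class. If the space is simply connected and a finiteness obstruction vanishes, then it is $\aone$-weakly equivalent to a rational smooth affine variety. No suspension is required. The models are built from twisted deformation spaces.
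\end{abstract}

\section*{Introduction}
In topology, the search for a geometric representative of a homotopy type often splits into a cohomological problem and a $K$-theoretic one. Wall showed that a finitely dominated space is dominated by a finite complex of dimension $n\geq 3$ precisely when its cohomology with local coefficients vanishes above degree $n$. A class in a reduced $K_0$ then decides whether it is equivalent to such a complex \cite{Wall}. This paper develops a counterpart in the Morel--Voevodsky $\aone$-homotopy category \cite{MV}, with smooth affine varieties in the role of finite complexes. The problem was posed by Asok, Dubouloz and {\O}stv{\ae}r \cite[Question 1]{ADO}, and we take it up in the following form.

\begin{questionintro}
Is there an intrinsic condition on a motivic space that guarantees a smooth representative? To what extent is the representative unique?
\end{questionintro}

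One necessary condition is readily available. The cohomology of a smooth scheme with coefficients in a strictly $\aone$-invariant sheaf $M$ is computed by a Gersten complex, whose term in degree $n$ is built from the $n$-fold contraction $M_{-n}$. We therefore say that a motivic space $\sX$ satisfies {\em Gersten vanishing} if, for every $n\geq 1$,
\[
M_{-n}=0\quad\Longrightarrow\quad H^n(\sX,M)=0.
\]
When $n=1$ we allow $M$ to be any strongly $\aone$-invariant sheaf of groups. Our main result says that for connected spaces, and up to retracts, nothing else is needed.

\begin{thmintro}[See Theorem~\ref{thm:main}]\label{thmintro:main}
Assume $k$ is an infinite perfect field and $\sX$ is a compact, pointed, $\aone$-connected motivic space over $k$. The following conditions are equivalent.
\begin{enumerate}
\item The space $\sX$ satisfies Gersten vanishing.
\item The space $\sX$ is an $\aone$-homotopy retract of a smooth $k$-scheme.
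\item The space $\sX$ is an $\aone$-homotopy retract of a rational smooth affine $k$-variety.
\item The space $\sX$ is $\aone$-weakly equivalent to a union $\bigcup_n Y_n$ of rational smooth affine varieties along closed immersions.
\end{enumerate}
\end{thmintro}

The varieties we construct are {\em parameterizable}: they receive a morphism from an affine space that has a rational section. Within this class the homotopy type determines the model, in the following sense.

\begin{thmintro}[See Theorem~\ref{thm:unique}]
Suppose $Y$ and $Y'$ are unions of sequences of parameterizable smooth affine varieties along closed immersions. Then $Y$ and $Y'$ are $\aone$-weakly equivalent if and only if the ind-schemes $Y\times\A^\infty$ and $Y'\times \A^\infty$ are isomorphic.
\end{thmintro}

Next we ask for a model of finite type. If $\sX$ is simply connected and satisfies the conditions of Theorem~\ref{thmintro:main}, then its $S^1$-suspension spectrum is a summand of a finite complex with cells $\Sigma^m\gm^{\wedge q}\wedge Z_+$, where $q\geq 2$ and $Z$ is smooth. A class $w(\sX)$ in a reduced $K_0$ measures whether it is itself such a complex (Definition~\ref{defn:wall}).

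\begin{thmintro}[See Theorem~\ref{thm:finite} and Corollary~\ref{cor:finite}]\label{thmintro:finite}
Assume $\sX$ is compact, $\aone$-simply connected and satisfies Gersten vanishing. If $w(\sX)=0$, then $\sX$ is $\aone$-weakly equivalent to a rational smooth affine variety. In particular, a simply connected space built by finite pointed homotopy colimits from spaces $\gm^{\wedge q}\wedge Z_+$, $q\geq 2$, has a smooth affine model if and only if it satisfies Gersten vanishing.
\end{thmintro}

For example, Thom spaces of vector bundles of rank at least $2$ and smash products of $\aone$-connected rational smooth varieties have smooth affine models. Section~\ref{s:examples} contains these and other applications.

\begin{remintro}
Theorem~\ref{thmintro:main} is false without connectedness (Example~\ref{ex:disconnected}). Theorem~\ref{thmintro:finite} is less complete than Wall's theorem in two respects. It assumes simple connectivity, and we do not know that $w(\sX)=0$ is necessary: a smooth model for $\sX$ only yields $w({\mathbb P}^1\wedge{\mathbb P}^1\wedge\sX)=0$.
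\end{remintro}

The closest earlier work is \cite{ADF}, which models the spheres $({\mathbb P}^1)^{\wedge n}$ by affine quadrics, and \cite[Theorem 4.1.1]{ADO}, which models ${\mathbb P}^1\wedge N$ by the deformation space of an embedding of $N$ in affine space. We let the embedding depend on the deformation parameter, with a pole at the origin. The resulting varieties model mapping cones rather than suspensions. An analogy between affine modifications and handle attachments is also drawn in \cite[Remark 1]{ADWW}.

To iterate this construction, we need attaching maps in the homotopy category to be actual morphisms. Section~\ref{s:maps} shows that this is so for parameterizable targets. Section~\ref{s:deformation} constructs the twisted deformation spaces and shows that they are again parameterizable. Section~\ref{s:realization} uses Gersten vanishing to find cell structures of the shape that these spaces realize.

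\begin{remintro}
Several of our techniques are adapted from elsewhere. Section~\ref{s:maps} uses Gromov's sprays and their localization \cite{Gromov}, Quillen patching \cite{Quillen} and Lindel's reduction to affine space \cite{Lindel}. Lemma~\ref{lem:spread} is a polynomial analog of Banecki's theorem on retract rational varieties \cite{Banecki}, and Theorem~\ref{thm:naive} has a precedent in real algebraic geometry \cite{Kucharz}. Section~\ref{s:realization} uses principal refinements of Moore--Postnikov towers as in \cite{AFH}, and the cell trading of Whitehead and Wall. Weight structures generated by smooth varieties in stable motivic categories, which are related to Gersten vanishing, were studied by Bondarko and Kumallagov \cite{BK}.
\end{remintro}

\section{Preliminaries and conventions}
Throughout, $k$ is an infinite perfect field. Smooth schemes are separated and of finite type over $k$, and varieties are moreover irreducible. A {\em space} is an object of the $\infty$-category of $\aone$-invariant Nisnevich sheaves on smooth schemes. Unless we say otherwise, limits, colimits, equivalences and connectivity refer to this category, and $\pi_n$ denotes the $\aone$-homotopy sheaf. Smooth schemes are compact objects. A {\em spectrum} is a motivic $S^1$-spectrum. We put
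\[
T=\Sigma\gm\simeq{\mathbb P}^1,\qquad \sS(m,q,Z)=\Sigma^m\gm^{\wedge q}\wedge Z_+ .
\]
We use the symbol $\sS(m,q,Z)$ also for the corresponding spectrum, in which case $m$ may be negative.

\subsection{Homotopy sheaves}
We will use the following theorems of Morel \cite{MTrieste,MStable,MField}.
\begin{enumerate}[label=(M\arabic*)]
\item The sheaves $\pi_n$, $n\geq 1$, of a pointed space are strongly $\aone$-invariant. Strongly $\aone$-invariant sheaves are unramified, and the abelian ones are strictly $\aone$-invariant. Strictly $\aone$-invariant sheaves are closed under kernels and cokernels \cite[Chapters 2, 5 and 6]{MField}.
\item Contraction is an exact endofunctor of strongly $\aone$-invariant sheaves. If $\sY$ is pointed and connected, then $\Omega_{\gm}\sY$ is connected with homotopy sheaves $(\pi_n\sY)_{-1}$ \cite[Theorem 6.13, Lemma 7.33]{MField}. Thus, for a smooth variety $Z$ and $m\geq 1$,
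\begin{equation}\label{eqn:generic}
\colim_{Z^\circ\subset Z\text{ dense open}}[\sS(m,q,Z^\circ),\sY]_\ast=(\pi_m\sY)_{-q}(k(Z)).
\end{equation}
The same formula holds for spectra and all $m\in\Z$ \cite[\S 4.3]{MTrieste}.
\item If $M$ is strictly $\aone$-invariant and $M_{-n}=0$, then $H^i(X,M)=0$ for all smooth $X$ and all $i\geq n$, since the Rost--Schmid complex vanishes in these degrees \cite[Corollary 5.43]{MField}.
\item The $\aone$-localization functor preserves connectivity of Nisnevich sheaves of spaces and of spectra \cite{MStable}, \cite[Theorem 6.38]{MField}.
\end{enumerate}
We apply homotopy purity \cite[\S 3 Theorem 2.23]{MV} in the following form. If $U\subset X$ is dense open, then $X/U$ has a finite filtration with quotients $T^{\wedge c}\wedge Z_+$, where $Z$ is smooth, $c\geq\operatorname{codim}(X\smallsetminus U)\geq 1$ and $c+\dim Z\leq\dim X$. To see this, stratify $X\smallsetminus U$ by smooth subvarieties with trivial normal bundles.

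\begin{lem}\label{lem:hurewicz}
Let $n\geq 1$, and let $p:\sY\to\sX$ be a map of pointed connected spaces whose fiber $\sF$ is $(n-1)$-connected.
\begin{enumerate}
\item Suppose $\chi:\pi_n\sF\to A$ is a $\pi_1\sY$-invariant epimorphism onto a strictly $\aone$-invariant sheaf. Then $p$ lifts to the fiber $\sX'$ of a map $\sX\to K(A,n+1)$, and the fiber of $\sY\to\sX'$ is the fiber of $\chi:\sF\to K(A,n)$.
\item If $\sY$ is simply connected, then $E=\Sigma^\infty\cofib(p)$ is $n$-connected, and the canonical map $\Sigma\sF\to\cofib(p)$ induces $\pi_n\sF\cong\pi_{n+1}E$.
\end{enumerate}
Likewise, $\pi_n\sF\cong\pi_n\Sigma^\infty\sF$ for every $(n-1)$-connected space $\sF$ with $\pi_n\sF$ abelian.
\end{lem}

\begin{proof}
Form cofibers and suspension spectra in Nisnevich sheaves, and apply the classical Hurewicz theorems to stalks. The cofiber of $p$ has no reduced homology below degree $n+1$, and in that degree its homology is the sheaf of $\pi_1\sY$-coinvariants of $\pi_n\sF$. Hence $\chi$ defines a map from the cofiber to $K(A,n+1)$, which proves (1). The other assertions hold before $\aone$-localization. By (M4), localization does not change the lowest homotopy sheaf of a sheaf of spectra if that sheaf is strictly $\aone$-invariant.
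\end{proof}

\subsection{Gersten vanishing}
A sheaf is {\em birational} if restriction to dense open subschemes is bijective.

\begin{lem}\label{lem:birational}
A sheaf of groups $M$ is birational if and only if it is strongly $\aone$-invariant and $M_{-1}=1$. In that case $H^1(X,M)=\ast$ for every smooth $X$. If $Q$ is a birational sheaf of sets, then the sheaf $\underline{\operatorname{Aut}}(Q)$ is birational.
\end{lem}

\begin{proof}
A birational presheaf is $\aone$-invariant \cite[Theorem 1.7.2]{KS}, and so has trivial contraction. On the small Nisnevich site of $X$, a birational sheaf is a direct image from the generic points, so its torsors are trivial. Conversely, if $M$ is strongly $\aone$-invariant and $M_{-1}=1$, then $\Omega_{\gm}BM\simeq\ast$ by (M2). By purity, $\Map_\ast(X/U,BM)\simeq\ast$ for $U$ dense in $X$. This is the fiber of $\Map(X,BM)\to\Map(U,BM)$, whence $M(X)\cong M(U)$. Finally, $\Hom(X\times Q',Q)\cong\Hom(U\times Q',Q)$ for representable $Q'$, hence for every sheaf $Q'$, and we take $Q'=Q$.
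\end{proof}

\begin{defn}
A space $\sX$ satisfies {\em Gersten vanishing} if $H^n(\sX,M)=[\sX,K(M,n)]$ is trivial for every $n\geq 1$ and every strongly $\aone$-invariant sheaf $M$, abelian if $n\geq 2$, such that $M_{-n}$ is trivial.
\end{defn}

By (M3) and Lemma~\ref{lem:birational}, retracts of smooth schemes satisfy Gersten vanishing. If $\sX$ is pointed and connected, then $\Map_\ast(\sX,BM)$ is the set $\Hom(\pi_1\sX,M)$. The case $n=1$ of Gersten vanishing therefore implies that {\em every action of $\pi_1\sX$ on a birational sheaf is trivial}.

\section{Maps into parameterizable varieties}\label{s:maps}
The goal of this section is to represent motivic homotopy classes by morphisms. Below, $Y$ is an affine $k$-scheme of finite type, and letters such as $t$, $x$ and $\gamma$ may denote tuples of variables. We will often {\em clear denominators} as follows: if $f\in B$ is not a zero-divisor, $h\in Y(B_f[t])$ and $h(0)\in Y(B)$, then $h(f^lt)\in Y(B[t])$ for $l\gg 0$.

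\subsection{Factoring through affine space}
\begin{defn}
A morphism to $Y$ is {\em elementary} if it factors through some $k$-morphism $\A^N\to Y$. A smooth affine variety $Y$ is {\em parameterizable} if the inclusion of some dense open subscheme is elementary. A {\em chart} $(p,\kappa,\sigma)$ consists of a function $p\neq 0$ on $Y$ and morphisms $\kappa:\A^N\to Y$ and $\sigma:Y_p\to\A^N$ such that $\kappa\sigma$ is the inclusion.
\end{defn}

A {\em patching datum} $(A\to B,f)$ is a map of $k$-algebras with an element $f\in A$, which is a zero-divisor in neither ring, such that $A/f\cong B/f$. In that case $B_f=A_f+f^lB$ for every $l$, and $A=A_f\times_{B_f}B$. Adjoining variables gives another patching datum.

\begin{lem}\label{lem:approx}
Let $(A\to B,f)$ be a patching datum. Suppose $\kappa\in Y(A_f[x_1,\ldots,x_N])$ and $a\in B_f^N$ satisfy $\kappa(a)\in Y(B)$. Then one can write $a=a'+f^lc$, with $a'\in A_f^N$ and $c\in B^N$, in such a way that $H(\gamma)=\kappa(a'+f^l\gamma)$ lies in $Y(A[\gamma])$. In particular $\kappa(a)=H(c)$.
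\end{lem}

\begin{proof}
Choose $l$ with $\kappa(a+f^l\gamma)\in Y(B[\gamma])$, and then choose $a'$ and $c$. The image of $H\in Y(A_f[\gamma])$ in $Y(B_f[\gamma])$ is $\kappa(a+f^l(\gamma-c))$, which lies in $Y(B[\gamma])$.
\end{proof}

\begin{lem}\label{lem:presentation}
Let $S$ be a smooth affine variety of dimension $d$ and $Z\subset S$ a reduced divisor. Every finite set of points of $S$ has an affine neighborhood $S'$ with a patching datum $(k[x_1,\ldots,x_d]\to\OO(S'),f)$ such that $f$ defines $Z\cap S'$. In particular, every smooth variety has a dense open subscheme isomorphic to a closed hypersurface in an affine space.
\end{lem}

\begin{proof}
We may assume the points are closed. Gabber's presentation lemma \cite[Theorem 3.1.1]{CTHK} provides an open $V\subset\A^{d-1}$, a neighborhood $S'$ and an \'etale map $\varphi=(\psi,z):S'\to V\times\aone$ with the following properties: $Z'=Z\cap S'$ is finite over $V$, $\varphi|_{Z'}$ is a closed immersion, and $\varphi^{-1}\varphi(Z')=Z'$. After shrinking, $V=\{q\neq 0\}$ and $S'$ is affine. After multiplying $z$ by a power of $q$, the function $z|_{Z'}$ is integral over $k[\psi]$.

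Let $R\subset\OO(Z')$ be the subalgebra generated by $\psi$ and $z+q^{-1}$. Then $q^{-1}$ is integral over $R$ and $q\in R$, so $q^{-1}\in R$ and $R=\OO(Z')$. Thus $(\psi,z+q^{-1}):S'\to\A^d$ embeds $Z'$ as a closed hypersurface, and we let $f$ be its equation. For the last assertion, apply the first to $Z\times 0\subset Z\times\aone$ with $Z$ affine.
\end{proof}

\begin{lem}\label{lem:spread}
Let $S$ be a smooth affine variety. If $h:S\times\A^n\to Y$ is elementary over the generic point of $S$, then it is elementary over a neighborhood of any finite set of points of $S$.
\end{lem}

\begin{proof}
Over the complement of some divisor $Z\subset S$ we have $h=\kappa(a)$, with $\kappa$ defined over $k$. Apply Lemma~\ref{lem:presentation}, and then Lemma~\ref{lem:approx} to $k[x,t]\to\OO(S')[t]$. The resulting $H$ is defined over the polynomial ring $k[x,t,\gamma]$.
\end{proof}

\begin{cor}\label{cor:connected}
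If $Y$ is parameterizable, then every finite set of points of $Y$ lies in a chart, $Y(k)\neq\emptyset$, and $Y$ is connected.
\end{cor}

\begin{proof}
Apply Lemma~\ref{lem:spread} to the identity. The map $Y\to\pi_0Y$ is an epimorphism of sheaves. It is constant on each chart, with value the class of a $k$-point, and any two $k$-points lie in a common chart.
\end{proof}

\subsection{Sprays}
In the rest of this section $Y$ is parameterizable. A {\em spray} is a morphism $\theta:Y\times\A^n\to Y$ with $\theta(y,0)=y$. If $\theta$ and $\theta'$ are sprays, so is $\theta'(\theta(y,a),a')$.

\begin{lem}\label{lem:spray}
Let $A$ be a Noetherian $k$-algebra and $I$ an ideal contained in its Jacobson radical. If $\alpha,\beta\in Y(A)$ agree modulo $I$, then $\beta=\theta(\alpha,a)$ for some spray $\theta$ and some tuple $a$ of elements of $I$.
\end{lem}

\begin{proof}
By Noetherian induction we may assume that $A\neq 0$ and that the statement holds for proper quotients of $A$. Choose a chart $(p,\kappa,\sigma)$ such that $f=p(\beta)$ is not nilpotent, and choose $e$ such that $p^e\sigma$ is regular on $Y$. Clearing denominators gives a spray $\theta(y,c)=\kappa(\sigma(y)+p(y)^lc)$.

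Let $n$ be large. By the Artin--Rees lemma, $I\cap f^{n'}A\subset f^nI$ for some $n'$. Apply the inductive hypothesis to $A/f^{n'}$ and lift the parameters to $I$. After moving $\alpha$ by the resulting spray, we may assume $\alpha\equiv\beta$ modulo $f^nI$. Then $p(\alpha)=fu$ for a unit $u\in 1+f^{n-1}I$. Hence $p(\alpha)^{-l}(\sigma(\beta)-\sigma(\alpha))$ is the image in $A_f^N$ of a tuple $c$ of elements of $f^{n-1-e-l}I$. The points $\theta(\alpha,c)$ and $\beta$ agree in $A_f$ and in $A/f^{n-1-e-l}$. For $n\gg 0$ the ring $A$ embeds in the product of these two rings.
\end{proof}

\begin{lem}\label{lem:transport}
Let $B$ be a Noetherian regular $k$-algebra, $I\subset B$ an ideal and $h\in Y(B[t])$. If $\beta\in Y(B)$ agrees with $h(0)$ modulo $I$, then there exists $h'\in Y(B[t])$ with $h'(0)=\beta$ and $h'\equiv h$ modulo $I$.
\end{lem}

\begin{proof}
We may assume that $B$ is a domain and $I\neq B$. Lemma~\ref{lem:spray}, applied to $(1+I)^{-1}B$, gives $q\in 1+I$ and an identity $\beta=\theta(h(0),a)$ with the entries of $a$ in $IB_q$. Take $h'(t)=\theta(h(q^lt),a)$ with $l\gg 0$.
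\end{proof}

\begin{prop}\label{prop:field}
If $K/k$ is a finitely generated field extension, then every morphism $h:\aone_K\to Y$ is elementary.
\end{prop}

\begin{proof}
Since $k$ is perfect, $K$ is the function field of a hypersurface in an affine space. Let $R$ be the local ring of the affine space along that hypersurface, $\varpi$ a uniformizer, and $L=k(x)$ the fraction field.

{\em Step 1: every $H\in Y(R[t_1,\ldots,t_n])$ is elementary.} By Lemma~\ref{lem:spread} it suffices to show this over $L$. Write $H(0)=\kappa(a)$ with $a\in L^N$, using a chart. Apply Lemma~\ref{lem:transport} to the polynomial ring $L[b]$ and the ideal $(b-a)$. We obtain $H'\in Y(L[b,t])$ with $H'(b,0)=\kappa(b)$ and $H'(a,t)=H(t)$. For a suitable non-zero $q\in k[x]$ we have $H'(b,qt)\in Y(k[x,b,t])$, and $H$ factors through this morphism.

It now suffices to factor $h\in Y(K[t])$ through a polynomial ring over $R$. Choose a chart $(p,\kappa,\sigma)$ with $m=p(h)\neq 0$. We may assume $m$ is not a unit. Let $\OO$ be the semi-localization of $R[t]$ at the maximal ideals lying over the zeros of $m$ in $\aone_K$. The restriction of $h$ to $\OO/\varpi$ lands in a chart, so it lifts to some $h'\in Y(\OO)$. Put $\mu=p(h')$ and $C=\OO/\mu$. Then $C$ is flat over $R$, and $C/\varpi=K[t]/m$.

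{\em Step 2: there is $\tau\in t+\varpi\OO$ such that $R[\tau]\to C$ is surjective.} Up to a unit, $\mu$ is a polynomial $\mu_0\in R[t]$ not divisible by $\varpi$. Since $R[t]/\mu_0$ has finitely many primes, $C=R[t,q^{-1}]/\mu_0$ for some $q\in R[t]\cap\OO^\times$. The residue fields of the minimal primes of $C$ are finite over $L$, so they carry only finitely many valuations $v$ that are non-negative on $R$. Put $\tau=t+\varpi q^{-e}$, with $e$ so large that $v(\tau)<0$ for each such $v$ with $v(q)>0$. Then $v(\tau)\geq 0$ implies $v(q^{-1})\geq 0$ and $v(t)\geq 0$. Hence $C$ is finite over the image $C_0$ of $R[\tau]$. The element $\varpi$ lies in the Jacobson radical of $C$, hence in that of $C_0$, and $C=C_0+\varpi C$. Nakayama's lemma gives $C=C_0$.

{\em Step 3.} By flatness and Gauss's lemma, the kernel of $R[\tau]\to C$ is generated by one polynomial $f$. Its reduction modulo $\varpi$ generates the ideal $(m)$, so $f(\tau)/\mu$ is a unit of $\OO$. Thus $(R[\tau]\to\OO,f)$ is a patching datum. Lemma~\ref{lem:approx} yields $\sigma(h')=a'+f^lc$ and $H=\kappa(a'+f^l\gamma)\in Y(R[\tau,\gamma])$. Modulo $\varpi$, the first equation shows that the entries of $\bar c$ lie in $K[t]_m\cap(\OO/\varpi)=K[t]$. Therefore $h$ is the image of $H$ under the map $R[\tau,\gamma]\to K[t]$ given by $\tau\mapsto t$ and $\gamma\mapsto\bar c$.
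\end{proof}

\begin{prop}\label{prop:lifting}
Let $B$ be a smooth $k$-algebra and $h\in Y(B[t])$, where $t$ is a single variable. Then $h(1)=\theta(h(0),b)$ for some spray $\theta$ and some $b\in B^n$. In particular, if $h(0)$ lifts along a surjection $A\to B$, then so does $h(1)$.
\end{prop}

\begin{proof}
We may assume $B$ is a domain. Write $\alpha\leadsto\beta$ if $\beta=\theta(\alpha,b)$ for some spray $\theta$ and some $b$. This relation is transitive and compatible with ring maps. The substitutions $u\mapsto r'u$ and $t\mapsto t+r'u$ therefore show that
\[
\mathfrak a=\{r\in B: h(t)\leadsto h(t+ru)\text{ in }Y(B[t,u])\}
\]
is an ideal. It suffices to prove $\mathfrak a=B$.

By Proposition~\ref{prop:field} and Lemma~\ref{lem:spread}, $\Spec B$ is covered by open sets $\Spec B_f$ over which $h(t)=\kappa(b(t)/f)$, where $\kappa:\A^N\to Y$ and $b\in B[t]^N$. Apply Lemma~\ref{lem:transport} to the ideal of the graph of $\kappa$ in $Y\times\A^N$. We obtain $g:Y\times\A^N\times\A^N\to Y$ with
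\[
g(y,a,0)=y,\qquad g(\kappa(a),a,c)=\kappa(a+c).
\]
For $l\gg 0$, the formula $\theta(y,b,s,c)=g(y,b/s,s^lc)$ defines a spray. With $c=f^{-l-1}(b(t+f^{l+1}u)-b(t))$ we have $h(t+f^{l+1}u)=\theta(h(t),b(t),f,c)$. Hence $f^{l+1}\in\mathfrak a$, and these elements generate the unit ideal.
\end{proof}

\subsection{Representability and extension}
Write $\Sing Y(A)$ for the simplicial set $Y(A[\Delta^\bullet])$.

\begin{thm}\label{thm:naive}
Assume $Y$ is parameterizable, and let $S_0\subset S$ be a closed immersion of smooth affine schemes, with $S_0$ possibly empty. Suppose a class $\xi\in[S,Y]$ restricts to the class of a morphism $\alpha:S_0\to Y$. Then $\xi$ is represented by a morphism $S\to Y$ extending $\alpha$.
\end{thm}

\begin{proof}
It suffices to prove two claims: $\Sing Y$ sends surjections $A\to A/I$ of smooth algebras to Kan fibrations, and $\pi_0\Sing Y(A)=[\Spec A,Y]$ for every smooth algebra $A$.

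For the first claim, identify a horn in $\Delta^n$ with the union of the coordinate hyperplanes in $\A^n$. We are given $h\in Y((A/I)[t_1,\ldots,t_n])$ and compatible lifts $h_j\in Y(A[t]/t_j)$ of its restrictions. Since $h(0)$ lifts, Proposition~\ref{prop:lifting}, applied to the homotopy $h(\lambda t)$, gives a lift $\tilde h\in Y(A[t])$ of $h$. Suppose $\tilde h$ restricts to $h_1,\ldots,h_{j-1}$. Apply Lemma~\ref{lem:transport} to the ring $A[t]/t_j$, the variable $t_j$, the point $h_j$ and the ideal $I[t]\cap(t_1)\cap\cdots\cap(t_{j-1})$. This produces a lift that restricts to $h_1,\ldots,h_j$, and induction on $j$ proves the claim.

By \cite[Proposition 2.1.3]{AHW}, the second claim follows from affine Nisnevich excision. Explicitly, for an \'etale map $A\to B$ of smooth algebras and $f\in A$ with $A/f\cong B/f$, we must show that $\Sing Y(A)$ is the homotopy fiber product of $\Sing Y(A_f)$ and $\Sing Y(B)$ over $\Sing Y(B_f)$. We may assume that $A$ is a domain and $f\neq 0$, so that $(A\to B,f)$ is a patching datum. Choose generators $b\in B^n$ of $B$ over $A$, and set
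\[
R=A_f[x]\times_{B_f}B=\{P\in A_f[x]:P(b)\in B\}.
\]
The map $A_f[x]\to B_f$ is surjective, and $\Sing Y(A_f)\simeq\Sing Y(A_f[x])$. By the first claim, the homotopy fiber product is therefore $\Sing Y(R)$.

Let $R'\subset R$ be a finitely generated $A$-subalgebra. Choose $l$ such that $P(b+f^l\gamma)\in B[\gamma]$ for its generators $P$, and choose $a\in A^n$ with $a\equiv b$ modulo $f^l$. Then $P(x)\mapsto P(a+t(x-a))$ is an $A$-algebra map $R'\to R[t]$. At $t=1$ it is the inclusion, and at $t=0$ it is a retraction $R'\to A$. Since $\Sing Y$ commutes with filtered colimits, $\Sing Y(A)\to\Sing Y(R)$ is bijective on components and on all homotopy groups.
\end{proof}

\section{Twisted deformation spaces}\label{s:deformation}
In this section we construct the smooth affine models. We begin with a trivial family over an open subset of the affine line and fill in the missing fibers in a prescribed way.

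\subsection{Construction and structural properties}
\begin{construction}\label{construction:twisted}
We assume given:
\begin{enumerate}
\item a non-zero polynomial $u\in k[s]$, with non-vanishing locus $G\subset\aone$;
\item a non-empty smooth affine scheme $X=\Spec B$ with a flat morphism $X\to\aone$;
\item a smooth affine variety $Y$ and a morphism $\phi:X_G\to Y$.
\end{enumerate}
We seek a model for the pushout $(Y\times G)\sqcup_{X_G}X$. We first make some changes that do not affect this pushout.

Replace $X$ and $Y$ by total spaces of vector bundles, so that both have trivial cotangent bundle and $X$ is equidimensional. Next choose a closed immersion $\iota:X\to\A^n$, and replace $Y$ and $\phi$ by $Y\times\A^n$ and $(\phi,\iota)$. Now $X_G\to Y\times G$ is a closed immersion. Its conormal module is stably free, and it becomes free on increasing $n$. Let $I$ be its ideal and let $g_1,\ldots,g_r$ lift a basis of $I/I^2$. There is $e\in I$ with $(1-e)I\subset(g_1,\ldots,g_r)$. Replace $Y$ and $\phi$ by $Y\times\Spec k[z]$ and $(\phi,1)$, and adjoin the equation $(1-e)z-1$. We may thus assume $I=(g_1,\ldots,g_r)$, where $r$ is the codimension.

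Choose a finitely generated $k[s]$-subalgebra $R\subset\OO(Y\times G)$ that contains the $g_i$, has image $B$ in $B_u$, and satisfies $R_u=\OO(Y\times G)$. Let $J$ be the kernel of $R\to B$, and choose $m$ with $u^mJ\subset(g_1,\ldots,g_r)R$. The {\em twisted deformation space} is the affine variety
\[
D=\Spec R[v_1,\ldots,v_r],\qquad v_i=g_i/u^{m+2}\in\OO(Y\times G).
\]
\end{construction}

\begin{prop}\label{prop:twisted}
The variety $D$ is smooth, and $D\simeq(Y\times G)\sqcup_{X_G}X$. Suppose moreover that $Y$ is rational and parameterizable, and that $X\to\aone$ has a section over the local ring of each point outside $G$. Then $D$ is rational and parameterizable.
\end{prop}

\begin{proof}
By construction $D_G=Y\times G$. Write $S=\OO(D)$, and let $D_0$ and $X_0$ be the zero schemes of $u$. We have $J\subset u^2(v)S$. It follows that $S/(v)=B$, so $X$ is a closed subscheme of $D$. It also follows that $R\to S/u^2(v)$ factors through $B$. Since $B$ is smooth over $k$, there are an \'etale map $S\to S'$, which is an isomorphism modulo $u^2(v)$, and a $k$-algebra map $\rho:B\to S'$ lifting $B\to S/u^2(v)$ \cite[Tag 07M7]{Stacks}. We have $\rho(u)=u(1+u\epsilon)$ with $\epsilon\in(v)$, and we may invert $1+u\epsilon$ in $S'$. Put $D'=\Spec S'$ and consider
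\[
\Phi=(\rho,v):D'\longrightarrow X\times\A^r.
\]
Over $X\times 0$ this map is an isomorphism, and over $X_0\times\A^r$ it is a closed immersion $D_0\to X_0\times\A^r$. Thus $\Phi$ is unramified along $X\cup D_0$. Its target is smooth, and its source has the same pure dimension, so $\Phi$ is \'etale along $X\cup D_0$. In particular $D$ is smooth. Moreover, $D_0$ is open and closed in $X_0\times\A^r$ and contains the zero section, so $D_0=X_0\times\A^r$.

Shrink $D'$ around $X\cup D_0$ so that $\Phi$ is \'etale, and view $D'$ as a smooth $X$-scheme through $\rho$. The map $D'_G\sqcup_{X_G}X\to D'$ of motivic spaces over $X$ is an equivalence over $X_G$. Its pullback to $X_0$ is the zero section of $X_0\times\A^r$. By the gluing theorem \cite[\S 3 Theorem 2.21]{MV}, it is an equivalence over $X$, and hence over $k$. Nisnevich descent gives $D\simeq D_G\sqcup_{D'_G}D'\simeq D_G\sqcup_{X_G}X$.

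We turn to the last assertion. A vector bundle over $Y$ is a retract of some $Y\times\A^n$, so the modified $Y$ is still rational and parameterizable. In particular $D$ is rational. Let $B'$ be the product of the local rings of $\aone$ at the zeros of $u$. Then $(k[s]\to B',u)$ is a patching datum, and the given sections define a point of $D(B')$. Choose a chart $(p,\kappa,\sigma)$ of $Y$ containing the images of the generic points of $\Spec B'$. Apply Lemma~\ref{lem:approx} to $(\kappa(x),s)\in D(k[s]_u[x])$. We find that $(s,\gamma)\mapsto(\kappa(a'+u^l\gamma),s)$ extends to a morphism $\A^{N+1}\to D$. It has the rational section $(y,s)\mapsto(s,u^{-l}(\sigma(y)-a'))$.
\end{proof}

\subsection{Wedge sums and mapping cones}
A {\em good model} of a space is a rational parameterizable variety equivalent to it. A pointed space is {\em basic} if it is a finite wedge of spaces of the following two kinds: $T\wedge N$, where $N$ is a pointed smooth affine scheme, and $X/X_f$, where $X$ is a smooth affine variety and $f\neq 0$.

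\begin{lem}\label{lem:basic}
Basic spaces have good models. In particular, they are connected.
\end{lem}

\begin{proof}
Given a smooth affine scheme $X$ and a flat map $f:X\to\aone$ with a section, put $P(X,f)=\gm\sqcup_{X_f}X$. The space $P(N\times\aone,\mathrm{pr})$ is the join of $\gm$ and $N$, which is $T\wedge N$. If $f$ is dominant, then $P(X\sqcup\aone,f\sqcup\mathrm{id})\simeq X/X_f$, and otherwise $X/X_f=\ast$. So it suffices to treat a finite wedge $\bigvee_iP(X_i,f_i)$.

Choose distinct $a_i\in k$. Let $G$ be their complement in $\aone$, put $G_i=G\cup\{a_i\}$, and let $X_i^\circ$ be the preimage of $G_i$ under $f_i+a_i$. Apply Proposition~\ref{prop:twisted} with $X=\coprod X_i^\circ$ and $Y=\Spec k$. We get a good model of the coproduct under $G$ of the spaces $P_i=G\sqcup_{(X_i^\circ)_G}X_i^\circ$. The sections give maps $G_i\to P_i$, and the coproduct of the $G_i$ under $G$ is $\aone$. Our space is therefore the coproduct under $\aone\simeq\ast$ of the spaces $\aone\sqcup_{G_i}P_i$. By Zariski descent,
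\[
\aone\sqcup_{G_i}P_i\simeq(\aone\smallsetminus a_i)\sqcup_GP_i\simeq P(X_i,f_i).\qedhere
\]
\end{proof}

\begin{lem}\label{lem:cone}
If $\sY$ and $\sY\vee\sC$ have good models, then so does the cofiber of any pointed map $\alpha:\gm\wedge\sC\to\sY$.
\end{lem}

\begin{proof}
Let $Y$ and $N$ be good models of $\sY$ and $\sY\vee\sC$. Consider the map $(\sY\vee\sC)\times\gm\to\sY$ given by the projection on $\sY\times\gm$ and by $\alpha$ on $\sC\times\gm$. By Theorem~\ref{thm:naive}, it is represented by a morphism $\phi:N\times\gm\to Y$. Proposition~\ref{prop:twisted}, with $X=N\times\aone$ and $G=\gm$, gives a good model for the pushout of
\[
\sY\times\gm\longleftarrow(\sY\vee\sC)\times\gm\longrightarrow\sY\vee\sC.
\]
The right-hand map collapses $\sY\times\gm$ to $\sY$. Performing this collapse first, we identify the pushout with that of $\sY\leftarrow(\gm)_+\wedge\sC\to\sC$. Here the left-hand map factors through $\alpha$. The pushout of $\gm\wedge\sC\leftarrow(\gm)_+\wedge\sC\to\sC$ is the cofiber of the identity of $\sC$, so it is contractible. The original pushout is thus $\cofib(\alpha)$.
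\end{proof}

\begin{defn}
A {\em $T$-complex} is a pointed space obtained from a basic space by taking, finitely many times, the cofiber of a map from $\gm\wedge T^{\wedge(n-1)}\wedge N$, where $n\geq 2$ and $N$ is a pointed smooth affine scheme. We refer to this as attaching a cell $T^{\wedge n}\wedge N$.
\end{defn}

\begin{thm}\label{thm:complex}
Every $T$-complex has a good model.
\end{thm}

\begin{proof}
Let $\mathbf C$ be the class of pointed spaces whose wedge with every basic space has a good model. By Lemma~\ref{lem:basic} it contains the basic spaces. By Lemma~\ref{lem:cone}, if $\sY$ and $\sY\vee\sC$ lie in $\mathbf C$, then so does the cofiber of any map $\gm\wedge\sC\to\sY$. For the trivial map, this cofiber is $\sY\vee(T\wedge\sC)$. Now let $\sY\in\mathbf C$. By definition $\sY\vee(T\wedge N)\in\mathbf C$, so by induction $\sY\vee(T^{\wedge j}\wedge N)\in\mathbf C$ for all $j\geq 1$. Hence $\mathbf C$ is closed under attaching cells.
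\end{proof}

\begin{rem}\label{rem:hypersurface}
Let $Z\subset\A^n$ be a smooth hypersurface and $N$ its complement, pointed by a $k$-point. Purity gives $\Sigma N\simeq T\wedge Z_+$, so $T^{\wedge m}\wedge N\simeq\sS(m,m+1,Z)$ for $m\geq 1$. Thus $\sS(1,2,Z)$ is basic. For $m\geq 2$ and $q\in\{m,m+1\}$, the cofiber of a map from $\sS(m-1,q,Z)$ to a $T$-complex is again a $T$-complex.
\end{rem}

\section{$\aone$-homotopy types of smooth affine varieties}\label{s:realization}
Theorem~\ref{thm:complex} reduces the existence of smooth models to a problem in homotopy theory, which we now treat.

\subsection{Domination by smooth schemes}
The following lemma is the reason that twisted coefficients are not needed in the definition of Gersten vanishing.

\begin{lem}\label{lem:nilpotent}
Let $\sH\to\sX$ be a map of pointed connected spaces with connected fiber $\sF$. Assume that every action of $\Gamma=\pi_1\sH$ on a birational sheaf is trivial. If $n\geq 1$ and $(\pi_n\sF)_{-n-1}$ is trivial, then $\pi_n\sF$ has a finite $\Gamma$-stable normal series whose quotients $A$ are strictly $\aone$-invariant, carry the trivial action, and satisfy $A_{-n-1}=0$.
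\end{lem}

\begin{proof}
Suppose $\Gamma$ acts by automorphisms on a strongly $\aone$-invariant sheaf $M$ with $M_{-r-1}$ trivial. The homotopy fixed points of $\Gamma$ on $BM$ are a limit of the $\aone$-local objects $\underline{\Map}(\Gamma^j,BM)$, and their fundamental sheaf is the fixed subsheaf $M^\Gamma$. Thus $M^\Gamma$ is strongly $\aone$-invariant.

The sheaf $M_{-r}$ is birational, so $\Gamma$ acts trivially on it. Take $m\in M_{-r}(U)\subset M(U\times\gm^r)$, a morphism $V\to U\times\gm^r$ and $g\in\Gamma(V)$. Then $g$ fixes the pullback of $m$ to $V\times U\times\gm^r$, and hence its pullback to $V$ along the graph. This proves that $(M^\Gamma)_{-r}=M_{-r}$.

If $M$ is abelian, it follows that $(M/M^\Gamma)_{-r}=0$, and induction on $r$ gives a finite filtration with trivial action on the quotients. This handles $n\geq 2$.

Now let $M=\pi_1\sF$ and $r=1$. Since $M$ acts on itself by conjugation through $M\to\Gamma$, the subsheaf $M^\Gamma$ is central. We obtain a fiber sequence of Nisnevich sheaves $BM\to B(M/M^\Gamma)\to K(M^\Gamma,2)$. The fiber and the base are $\aone$-local and the base is connected, so the total space is $\aone$-local. Thus $M/M^\Gamma$ is strongly $\aone$-invariant, and by (M2) its contraction is trivial. It is therefore birational. Hence $\Gamma$ acts trivially on it, and in particular it is abelian. In all cases $A_{-n-1}=0$ by exactness of contraction.
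\end{proof}

\begin{thm}\label{thm:main}
For a compact pointed connected space $\sX$, the following conditions are equivalent.
\begin{enumerate}
\item The space $\sX$ satisfies Gersten vanishing.
\item The space $\sX$ is a retract of a smooth scheme.
\item The space $\sX$ is a retract of a rational parameterizable variety.
\item The space $\sX$ is the colimit of a sequence of closed immersions of rational parameterizable varieties.
\end{enumerate}
The word ``parameterizable'' may be omitted in \textup{(3)} and \textup{(4)}.
\end{thm}

\begin{proof}
We know that (2) implies (1). With or without the word ``parameterizable'', (3) implies (2), and so does (4) by compactness. Assume (3), with $\sX$ a retract of $Y$. By Theorem~\ref{thm:naive}, the corresponding idempotent is represented by a morphism $e:Y\to Y$, and $\sX$ is the colimit of its iterates. Put $Y_0=Y$. Inductively, choose a closed immersion $\iota_n:Y_n\to\A^{N_n}$, and embed $Y_n$ in $Y_{n+1}=Y\times\A^{N_n}$ by $(e\circ\mathrm{pr}_Y,\iota_n)$. This gives (4).

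It remains to deduce (3) from (1). By Theorem~\ref{thm:complex}, it suffices to exhibit $\sX$ as a retract of a $T$-complex.

{\em Step 1: an approximation.} Let $\sH_0\to\sX$ be the wedge of representatives of all pointed maps $X/X_f\to\sX$, where $X$ is a smooth affine variety and $f\neq 0$. Given $\sH_i\to\sX$ with fiber $\sF_i$, form $\sH_{i+1}\to\sX$ by attaching a cell $T^{\wedge(n+1)}\wedge Z_+$ for every class of pointed maps $\sS(n,n+1,Z)\to\sF_i$, with $n\geq 1$ and $Z$ smooth affine. Let $p:\sH\to\sX$ be the colimit and $\sF$ its fiber. By compactness, every pointed map $\sS(n,n+1,Z)\to\sF$ of this kind is null.

Since $T$-complexes are compact, filtered colimits of $T$-complexes form a class closed under filtered colimits and under attaching cells. Thus $\sH$ is a filtered colimit of $T$-complexes. These are equivalent to connected smooth varieties. Hence $\sH$ is connected, and $\pi_1\sH$ acts trivially on every birational sheaf.

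{\em Step 2: the fiber is connected.} The sheaf $\pi_1\sX$ acts transitively on $Q=\pi_0\sF$. By Gersten vanishing, it suffices to show that $Q$ is birational. Comparing $Q$ with its direct image from generic points, we see that it is enough to prove that $Q(\OO)\to Q(L)$ is bijective whenever $\OO$ is a Henselian local ring of a smooth variety and $L$ is its fraction field. Below, $X$ denotes a sufficiently small affine Nisnevich neighborhood of the point in question.

Since $\pi_1\sX(\OO)$ acts transitively on $Q(\OO)$, injectivity can be checked over the base-point. A map $X\to\sF$ that is null on some $X_f$ factors through $X/X_f$. This space is connected by Lemma~\ref{lem:basic}, so the map is null on $\Spec\OO$.

For surjectivity, represent an element of $Q(L)$ by a loop $g$ in $\sX(X_f)$. The constant map $X\to\sX$, with the null-homotopy $g^{-1}$ over $X_f$, defines a pointed map $X/X_f\to\sX$. By construction this map lifts to $\sH$. A lift consists of a point $x\in\sH(X)$, a null-homotopy $\nu$ of $x|_{X_f}$, and a null-homotopy $\lambda$ of $p(x)$, such that $\lambda|_{X_f}\simeq g\circ p(\nu)$. The pair $(x,\lambda)$ is a point of $\sF(X)$, and $\nu$ identifies its restriction to $X_f$ with $(\ast,g)$.

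{\em Step 3: a section of $p$.} As $\sF$ is connected, Step 1 and \eqref{eqn:generic} show that $(\pi_n\sF)_{-n-1}$ is trivial for every $n\geq 1$. Apply Lemma~\ref{lem:hurewicz}(1) successively to the quotients furnished by Lemma~\ref{lem:nilpotent}. We obtain a factorization of $p$ through a tower
\[
\sH\longrightarrow\cdots\longrightarrow\sX_2\longrightarrow\sX_1\longrightarrow\sX_0=\sX.
\]
Each $\sX_{i+1}$ is the fiber of a map $\sX_i\to K(A,n+1)$ with $n\geq 1$ and $A_{-n-1}=0$. The connectivity of $\sH\to\sX_i$ tends to infinity. Since smooth schemes have finite Nisnevich homotopy dimension, $\sH\simeq\lim\sX_i$.

The obstruction to lifting a pointed map $\sX\to\sX_i$ to $\sX_{i+1}$ lies in $H^{n+1}(\sX,A)$, which is zero by Gersten vanishing. Thus $p$ has a pointed section. By compactness, the section factors through a $T$-complex.
\end{proof}

\begin{rem}\label{rem:simplyconnected}
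If $\sX$ is simply connected, then the conclusion of Step 2 is automatic and we may take $\sH_0=\ast$. In that case $\sX$ is a pointed retract of a finite complex built from cells $\sS(n,n,Z)$ with $n\geq 2$.
\end{rem}

\subsection{Uniqueness}
The next argument is the back-and-forth method familiar from the theory of ${\mathbb R}^\infty$-manifolds \cite{Sakai}.

\begin{thm}\label{thm:unique}
Let $Y=\bigcup Y_n$ and $Y'=\bigcup Y'_n$ be unions of sequences of parameterizable varieties along closed immersions. Then $Y\simeq Y'$ if and only if $Y\times\A^\infty\cong Y'\times\A^\infty$ as ind-schemes.
\end{thm}

\begin{proof}
One implication is clear. Put $P_n=Y_n\times\A^n$ and $P=\bigcup P_n$, and define $P'$ similarly. By an {\em embedding} in $P$ we mean a closed immersion in some $P_n$.

Let $S_0\subset S$ be a closed immersion of smooth affine schemes and $\alpha:S_0\to P$ an embedding. We claim that any $\xi\in[S,P]$ restricting to the class of $\alpha$ is represented by an embedding that extends $\alpha$. By compactness and Theorem~\ref{thm:naive}, there is an extension $\beta:S\to P_n$ in the class $\xi$. Since $\alpha$ is a closed immersion, $\OO(S)$ is generated over $\OO(P_n)$ by finitely many functions that vanish on $S_0$. Using these functions as further coordinates in $\A^\infty$ proves the claim.

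Let $\varphi:P\to P'$ be an equivalence. Represent $\varphi|_{P_{n_1}}$ by a closed immersion $P_{n_1}\to P'_{m_1}$. By the claim, $\varphi^{-1}|_{P'_{m_1}}$ is represented by a closed immersion $P'_{m_1}\to P_{n_2}$ whose restriction to $P_{n_1}$ is the inclusion. Continue alternately, with increasing indices. The resulting morphisms define mutually inverse maps of ind-schemes.
\end{proof}

\subsection{The finiteness obstruction}
Let $\bF$ be the smallest stable full subcategory of spectra containing the $\sS(m,q,Z)$ with $q\geq 2$, and let $\overline{\bF}$ be its closure under retracts. Call $\sS(m,q,Z)$ {\em admissible} if $q\geq 2$ and $m\leq q$. Let $\bW$ be the closure of the admissible cells under extensions. Then $\Sigma^{-1}\bW\subset\bW$ and $\bF=\bigcup_r\Sigma^r\bW$.

\begin{defn}\label{defn:wall}
Let $\sX$ be a compact simply connected space that satisfies Gersten vanishing. By Remark~\ref{rem:simplyconnected}, $\Sigma^\infty\sX$ is a summand of an object of $\bW$. The {\em finiteness obstruction} $w(\sX)$ is its class in the cokernel of $K_0(\bF)\to K_0(\overline{\bF})$.
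\end{defn}

By Thomason's classification of dense subcategories \cite[Theorem 2.1]{Thomason}, $w(\sX)=0$ if and only if $\Sigma^\infty\sX\in\bF$.

\begin{lem}\label{lem:summand}
If $E\in\bF$ is a summand of an object of $\bW$, then $E\in\bW$.
\end{lem}

\begin{proof}
Suppose $E\in\Sigma^r\bW$. We use induction on $r\geq 0$, the case $r=0$ being trivial. Let $H=E\oplus E'\in\bW$. The cofiber sequence $\Sigma^{-1}E\to E'\to H$ shows that $E'\in\Sigma^{r-1}\bW$, so $E'\in\bW$ by induction. The cofiber sequence $\Sigma^{-1}E'\to E\to H$ then shows that $E\in\bW$.
\end{proof}

Let $\bW^m_d$ be the closure under extensions of the admissible cells $\sS(j,q,Z)$ with $j\geq m$ and $q+\dim Z\leq d$. Its objects are $(m-1)$-connected by (M4), and $\bW^m_d=0$ for $m>d$.

\begin{lem}\label{lem:bottom}
Let $E\in\bW^m_d$. There is a map $C\to E$ with cofiber in $\bW^{m+1}_d$, where $C$ is a finite sum of admissible cells $\sS(m,q_i,Z_i)$ and the $Z_i$ are smooth varieties with $q_i+\dim Z_i\leq d$. The cofiber remains in $\bW^{m+1}_d$ when the $Z_i$ are replaced by dense open subschemes. If $m\geq 1$, then we may take $q_i\in\{m,m+1\}$.
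\end{lem}

\begin{proof}
Let $C^\circ\to C$ arise from shrinking the $Z_i$. By purity, its cofiber is an iterated extension of cells $\sS(m+c,q_i+c,Z')$ with $c\geq 1$ and $c+\dim Z'\leq\dim Z_i$. These lie in $\bW^{m+1}_d$, which proves the assertion about shrinking.

Suppose $E'\to E\to E''$ is a cofiber sequence in $\bW^m_d$, and that we have found $C'\to E'$ and $C''\to E''$. Since $\pi_m\Sigma E'=0$, formula \eqref{eqn:generic} shows that $C''\to E''$ lifts to $E$ after shrinking. Then $C'\oplus C''\to E$ has the required property.

It remains to treat a single cell $E=\sS(j,q,Z)$. Take $C=0$ if $j>m$, and $C=E$ if $j=m$. If $m\geq 1$ and $q\geq m+2$, then the projection $\sS(m,q-1,Z\times\gm)\to\sS(m,q,Z)$ has cofiber $\sS(m+1,q-1,Z)\in\bW_d^{m+1}$. Composing such projections lowers $q$ to $m+1$.
\end{proof}

\begin{thm}\label{thm:finite}
Let $\sX$ be a compact simply connected space that satisfies Gersten vanishing. If $w(\sX)=0$, then $\sX$ is equivalent to a $T$-complex, and hence to a rational smooth affine variety.
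\end{thm}

\begin{proof}
Put $E_0=\Sigma^\infty\sX$, a $1$-connected spectrum. By Lemma~\ref{lem:summand}, $E_0\in\bW^m_d$ for some $m\leq 1$ and some $d$. Choose $C\to E_0$ as in Lemma~\ref{lem:bottom}. After shrinking, this map is null by \eqref{eqn:generic}, so $E_0\oplus\Sigma C\in\bW^{m+1}_d$. If $m\leq 0$, then $\Sigma^2C$ is a sum of admissible cells, and the cofiber sequence $E_0\oplus\Sigma C\to E_0\to\Sigma^2C$ gives $E_0\in\bW_d^{m+1}$. We may therefore assume $m=1$. Then $C=\sS(1,2,Z)$ for a smooth scheme $Z$, and
\begin{equation}\label{eqn:start}
E_0\oplus\Sigma C\in\bW^2_d.
\end{equation}
By Lemma~\ref{lem:presentation}, we may shrink $Z$ so that its components are hypersurfaces in affine spaces. We do the same for all cells chosen below, so that Remark~\ref{rem:hypersurface} applies to them.

We will construct $T$-complexes $\sK_m$, $m\geq 1$, with maps to $\sX$, such that
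\[
E_m=\Sigma^\infty\cofib(\sK_m\to\sX)\in\bW_d^{m+1}
\]
for one fixed $d$. The sheaf $\pi_1\sK_1$ will be abelian, and $\sK_m$ will be simply connected for $m\geq 2$. This suffices: for $m$ large we have $E_m=0$, so the fiber of $\sK_m\to\sX$ is contractible by Lemma~\ref{lem:hurewicz}(2).

We use the following observation twice. Suppose $\sK$ is connected and there is an abelian sheaf $A$ such that $\Hom(\pi_1\sK,M)=\Hom(A,M)$, naturally in the strongly $\aone$-invariant sheaf $M$. Then $\pi_1\sK$ is the fundamental sheaf of the $\aone$-localization of $BA$. This localization is an $H$-space, so $\pi_1\sK$ is abelian.

{\em Construction of $\sK_1$.} Let $\sK_0$ be the basic space $\sS(1,2,Z)$. It is the suspension of the pointed sheaf $P=\gm^{\wedge 2}\wedge Z_+$, so homomorphisms $\pi_1\sK_0\to M$ correspond to pointed maps $P\to M$. The commutator of the universal map with itself is a map $(Z\times\gm^2)^2\to\pi_1\sK_0$. It is trivial whenever one of the $\gm$-coordinates is $1$, and so defines a section of $(\pi_1\sK_0)_{-3}$ over $Z\times Z\times\gm$. Over a dense open subscheme $Z'$, this section is represented by a map $\sS(1,3,Z')\to\sK_0$. Let $\sK_1$ be its cofiber.

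Since $M$ is unramified, homomorphisms $\pi_1\sK_1\to M$ correspond to pointed maps $P\to M$ with commuting values. These are the homomorphisms from the reduced free abelian sheaf on $P$, so $\pi_1\sK_1$ is abelian. Map $\sK_1$ trivially to $\sX$. There is a cofiber sequence $E_0\oplus\Sigma C\to E_1\to\sS(3,3,Z')$. By \eqref{eqn:start}, $E_1\in\bW^2_d$ after increasing $d$. From now on $d$ is fixed.

{\em Construction of $\sK_m$ for $m\geq 2$.} Let $\sF$ be the fiber of $\sK_{m-1}\to\sX$, which is connected. We claim that the canonical map $\pi_{m-1}\sF\to\pi_mE_{m-1}$ is an isomorphism. For $m\geq 3$ this follows from Lemma~\ref{lem:hurewicz}(2), because $E_{m-1}$ is $(m-1)$-connected. For $m=2$ we have $\sF=\sK_1\times\Omega\sX$ and $E_1=E_0\oplus\Sigma\Sigma^\infty\sK_1$, and the claim follows from the last assertion of that lemma.

Choose $\bigoplus_i\sS(m,q_i,Z_i)\to E_{m-1}$ as in Lemma~\ref{lem:bottom}, with $q_i\in\{m,m+1\}$. By the claim and \eqref{eqn:generic}, after shrinking the $Z_i$ this map is induced by a map of spaces
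\[
\bigvee_i\sS(m-1,q_i,Z_i)\longrightarrow\sF.
\]
Let $\sK_m$ be the cofiber of the composite with $\sF\to\sK_{m-1}$. It is a $T$-complex with a map to $\sX$. The spectrum $E_m$ is the cofiber of the chosen map to $E_{m-1}$, so it lies in $\bW_d^{m+1}$.

Finally, homomorphisms $\pi_1\sK_m\to M$ are the homomorphisms $\pi_1\sK_{m-1}\to M$ that kill the images of the attaching maps. Thus $\pi_1\sK_m$ is abelian, and so equals $\pi_1\Sigma^\infty\sK_m$. This sheaf vanishes because $\pi_2E_m=0=\pi_1E_0$.
\end{proof}

\begin{cor}\label{cor:finite}
Let $\sX$ be compact and simply connected.
\begin{enumerate}
\item If $\Sigma^\infty\sX\in\bF$, then $\sX$ has a smooth affine model if and only if it satisfies Gersten vanishing.
\item If $\Sigma^\infty\sX\in\bW$, then $\sX$ has a rational smooth affine model.
\end{enumerate}
\end{cor}

\begin{proof}
The first point is immediate from Theorem~\ref{thm:finite}. For the second we must check Gersten vanishing in degrees $n\geq 2$. If $M_{-n}=0$ and $m\leq q$, then $\tilde H^n(\sS(m,q,Z),M)=H^{n-m}(Z,M_{-q})$, which vanishes by (M3).
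\end{proof}

\section{Examples and applications}\label{s:examples}
\subsection{Spaces with smooth affine models}
\begin{cor}
The following spaces are equivalent to rational smooth affine varieties.
\begin{enumerate}
\item The quotient $X/U$, where $X$ is smooth and $U$ is open with complement of codimension at least $2$. This includes the Thom space of any vector bundle of rank at least $2$.
\item The smash product $X\wedge X'$ of two pointed, connected, rational smooth varieties.
\item The sphere $S^i\wedge\gm^{\wedge j}$, for $2\leq i\leq j$.
\end{enumerate}
\end{cor}

\begin{proof}
Locally on $X$, the map $X\to X/U$ factors through a space $V/V_f$ with $V$ affine, so $X/U$ is connected by Lemma~\ref{lem:basic}. Purity shows that $\Sigma^\infty(X/U)\in\bW$. It also shows that $\Map_\ast(X/U,BM)\simeq\ast$ for all strongly $\aone$-invariant $M$, so $X/U$ is simply connected. Now (1) follows from Corollary~\ref{cor:finite}(2), as does (3).

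In (2), the smash product is simply connected by (M4). It is a stable summand of $X\times X'$, so it satisfies Gersten vanishing. Choose a dense open $U\subset X$ that is also open in $\A^n$. By purity for $X/U$ and for $\A^n/U\simeq\Sigma U$, the spectrum $\Sigma^\infty X$ is a finite complex with cells $\sS(m,q,Z)$, $q\geq 1$. The same holds for $X'$. Hence $\Sigma^\infty(X\wedge X')\in\bF$, and Theorem~\ref{thm:finite} applies.
\end{proof}

The spheres in (3) with $i<j-1$ are among those for which \cite[Conjecture 2.3.3]{ADF} predicts that no smooth model exists.

\begin{ex}
The attaching maps in Corollary~\ref{cor:finite} are arbitrary, so cells may cancel topologically without cancelling motivically. Take $k=\cplx$, and let $\mathscr L$ be the cofiber of the seventh power map of $\gm$. A primitive seventh root of unity gives a map $S^1\to\mathscr L$ that generates $H_1(\mathscr L(\cplx))=\Z/7$. Self-maps of $\Sigma^2\gm$ are classified by $GW(\cplx)=\Z$ \cite[Corollary 6.43]{MField}, so $\Sigma^2\mathscr L\simeq(S^2\cup_7e^3)\wedge\gm$. The identity of $\Sigma^3\mathscr L$ therefore has order $7$, and $S^4\to\Sigma^3\mathscr L$ extends over $S^4\cup_7e^5$. Let $\sC$ be the cofiber of the extension. Its complex realization is contractible.

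The space $\gm^{\wedge 6}\wedge\sC$ has cells with $(m,q)=(3,7)$, $(4,7)$, $(5,6)$ and $(6,6)$. These are admissible, so it has a smooth affine model $X$, and $X(\cplx)$ is contractible. Only the last two cells contribute to motivic cohomology of weight $6$, whence $CH^6(X)=\Z/7$. For a subvariety $Z$ of codimension $6$ one has $c_6(\OO_Z)=-5!\,[Z]$, so $X$ carries a vector bundle that is not stably trivial. No $T$-suspension of $X$ is $\aone$-contractible, in contrast with \cite[Conjecture 5.3.11]{AO}.
\end{ex}

\subsection{Comparing models}
Theorem~\ref{thm:main} has content even when $\sX$ is already a smooth scheme.

\begin{cor}
Every $\aone$-connected smooth variety is an $\aone$-homotopy retract of a rational smooth affine variety, and is equivalent to an increasing union of such varieties.
\end{cor}

\begin{ex}
Let $P\in k[z]$ be non-constant with distinct roots, all in $k$. Consider the hypersurfaces $Q_{{\bf m},P}=\{\sum_{i=1}^nx_i^{m_i}t_i=P(z)\}$ of \cite[Example 4.2.5]{ADO}. If $P(a)=0$, then the substitutions $z=a+x_1^{m_1}z'$ and $t_i=x_1^{m_1}t_i'$, $i\geq 2$, define a birational morphism $\A^{2n}\to Q_{{\bf m},P}$. Thus $Q_{{\bf m},P}$ is parameterizable. It is shown in loc.\ cit.\ to be a wedge of $\deg P-1$ copies of $T^{\wedge n}$. By Theorem~\ref{thm:unique}, the ind-scheme $Q_{{\bf m},P}\times\A^\infty$ depends only on $n$ and $\deg P$.
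\end{ex}

\begin{ex}\label{ex:disconnected}
Connectedness cannot be dropped from Theorem~\ref{thm:main}. The space $\gm\vee\gm$ is compact and satisfies Gersten vanishing. It is represented by an $\aone$-rigid curve with two components, so every map to it from a smooth variety lands in one component. If it were a retract of a smooth scheme, it would be a retract of a single component of that scheme, which is therefore impossible.
\end{ex}

\begin{question}
Does $w(X)$ vanish for every simply connected smooth variety $X$? Is there a version of Theorem~\ref{thm:finite} for all connected spaces, with an obstruction group that depends on $\pi_1$?
\end{question}

\end{document}
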